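\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
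\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nor}{\operatorname{Nor}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Rotation Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For irrational $\theta$, let $\M_\theta$ be the crossed product of the weak closure of the rotation algebra by $\SL_2(\bbZ)$. We prove that $\M_\theta$ has no Cartan subalgebra. We also prove that $\M_{\theta'}$ is isomorphic to the amplification $\M_\theta^t$ exactly when $\bbZ+\theta\bbZ=t(\bbZ+\theta'\bbZ)$. This completes the classification, begun by Nicoara, Popa and Sasyk, of these factors for irrational $\theta$, and it determines their fundamental groups. One step of the first proof takes a join of partial normalizers, as in the theory of Cartan triples.
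\end{abstract}

\maketitle

\section{Introduction}

By the work of Rieffel~\cite{RieffelRot} and Pimsner--Voiculescu~\cite{PimsnerVoiculescu}, the irrational rotation $C^*$-algebra determines its angle $\theta$ up to sign and modulo $\bbZ$. Its weak closure $\N_\theta$ retains nothing, since it is always the hyperfinite II$_1$ factor. Nicoara, Popa and Sasyk~\cite{NPS} found that part of the information returns when one forms the crossed product
\[\M_\theta=\N_\theta\rtimes\SL_2(\bbZ).\]
We call these \emph{rotation factors}. Using relative property (T), they showed that only countably many of them embed in a given separable II$_1$ factor. Hence the rotation factors are mutually non-isomorphic modulo countable sets. The proof is a separability argument, and it does not distinguish two given irrational angles.

Two basic questions about these factors have, to our knowledge, remained open. The first is whether $\M_\theta$ determines $\theta$. The second is whether $\M_\theta$ has a Cartan subalgebra. It has one when $\theta$ is rational. For $\theta=0$ one obtains the group factor of $\bbZ^2\rtimes\SL_2(\bbZ)$, whose Cartan subalgebra Popa used to show that its fundamental group is trivial~\cite{PopaBetti}.

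The standard proofs that a factor has no Cartan subalgebra, such as those of Voiculescu~\cite{Voiculescu} and Ozawa--Popa~\cite{OzawaPopa}, exclude all diffuse regular amenable subalgebras. They cannot apply here, because $\N_\theta$ is such a subalgebra. A theorem of Popa and Vaes~\cite{PopaVaes} shows that a corner of any Cartan subalgebra embeds in $\N_\theta$, but it says nothing about what happens inside $\N_\theta$. Krogager and Vaes~\cite{KrogagerVaes} met the same difficulty for other crossed products of hyperfinite algebras, and resolved it for Cartan subalgebras of group measure space type.

In this paper we answer both questions. For irrational $\theta$, the factor $\M_\theta$ has no Cartan subalgebra (Theorem~\ref{T:noCartan}). For irrational $\theta,\theta'$ and $t>0$,
\[\M_{\theta'}\cong\M_\theta^{\,t}\quad\text{if and only if}\quad \bbZ+\theta\bbZ=t(\bbZ+\theta'\bbZ)\]
(Theorem~\ref{T:class}). In particular, $\M_\theta\cong\M_{\theta'}$ only when $\theta'\in\pm\theta+\bbZ$. The fundamental group of $\M_\theta$ is trivial unless $\theta$ is quadratic, in which case it is infinite cyclic. It agrees with the fundamental group of the rotation $C^*$-algebra, computed by Nawata and Watatani~\cite{NawataWatatani}. The absence of Cartan subalgebras and the ``only if'' direction hold for all finite index subgroups of $\SL_2(\bbZ)$. We do not treat subgroups of infinite index, and we do not classify the factors with rational angle.

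One step in the proof of Proposition~\ref{P:cartan} takes a join of partial normalizers, as in the approach of Donsig, Fuller and Pitts to Cartan triples~\cite{DFP}. There the regular subalgebra may be noncommutative, and the inclusion is encoded by an extension formed from its normalizers. Bimodules are recovered from the normalizers they contain, and partial normalizers are assembled by taking joins. In Section~\ref{S:ext} we turn both questions into questions about the action of $\SL_2(\bbZ)$ on $\N_\theta$ modulo inner automorphisms. A Cartan subalgebra produces a diffuse abelian subalgebra of $\N_\theta$ whose unitary conjugacy class is invariant. A stable isomorphism produces an invariant bimodule of finite index.

The inner automorphisms which occur are arbitrary, so we need data which they do not affect. Section~\ref{S:freq} shows that the directions of high Fourier frequencies are such data. This device comes from Burger's work on relative property (T)~\cite{Burger} and Ozawa's proof that the group factor of $\bbZ^2\rtimes\SL_2(\bbZ)$ is solid~\cite{OzawaSolid}.

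In Section~\ref{S:entropy} we smooth the conditional expectation onto an invariant abelian subalgebra by a heat kernel and measure its entropy. Invariance forces the entropy to grow as fast as it would on a commutative torus. Irrationality of $\theta$ allows only half of that growth. We take square roots of densities as in the theory of weak compactness~\cite{OzawaPopa}; a recent use of this device is in Zhao's work on Bernoulli crossed products~\cite{Zhao}. The Schur test we apply is a form of Herz's majorization principle~\cite{Herz}, and we sum entropy increments over scales as in~\cite{HochmanShmerkin}.

In Section~\ref{S:bimodule} we show that an invariant bimodule moves frequencies by a linear map, up to bounded error. The aim of finding large Fourier coefficients is suggested by~\cite{IPV}, although we reach it by a different argument, using three unipotent elements. Section~\ref{S:examples} constructs the isomorphisms which do exist, and an appendix contains two elementary estimates.

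\section{Rotation factors and their extensions}\label{S:ext}

The goals of this section are Propositions~\ref{P:cartan} and~\ref{P:bimodule}, which reduce our two problems to statements about $\N_\theta$. We first fix notation. For an inclusion $\A\subseteq\M$, we write $\Nor_\M(\A)$ for the group of unitaries of $\M$ normalizing $\A$. The subalgebra $\A$ is \emph{regular} if this group generates $\M$, and a \emph{Cartan subalgebra} of a II$_1$ factor is a regular maximal abelian subalgebra.

\begin{definition}
For $\theta\in\bbR$, let $(\N_\theta,\tau)$ be the tracial von Neumann algebra generated by unitaries $u_h$, $h\in\bbZ^2$, with
\[u_hu_k=e^{\pi i\theta\det(h,k)}u_{h+k}\quad\text{and}\quad\tau(u_h)=0\ \text{ for }h\ne0.\]
For $g\in\SL_2(\bbZ)$ and $x\in\bbR^2$, define automorphisms by
\[\alpha_g(u_h)=u_{gh}\quad\text{and}\quad\beta_x(u_h)=e^{2\pi i\ip{x,h}}u_h.\]
For a finite index subgroup $\Gamma\subseteq\SL_2(\bbZ)$, put $\M_\theta(\Gamma):=\N_\theta\rtimes_\alpha\Gamma$, with canonical unitaries $v_g$. Finally, put $\M_\theta:=\M_\theta(\SL_2(\bbZ))$ and $\Lambda_\theta:=\bbZ+\theta\bbZ$.
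\end{definition}

Except in Example~\ref{E:rational}, all angles are irrational. All groups denoted $\Gamma$, $\Gamma_1$ or $\Gamma_2$ have finite index in $\SL_2(\bbZ)$.

\begin{lemma}\label{L:basic}
Let $\N=\N_\theta$ and $\M=\M_\theta(\Gamma)$.
\begin{enumerate}
\item $\N$ is an amenable II$_1$ factor and $\N'\cap\M=\bbC$. In particular, $\alpha_g$ is outer for $g\neq1$.
\item $\beta_x$ is inner if and only if $x\in\Lambda_\theta\times\Lambda_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $u_hu_ku_h^*=e^{2\pi i\theta\det(h,k)}u_k$. So the $u_k$ form an orthonormal basis of joint eigenvectors for the maps $\Ad u_h$, with distinct eigencharacters. Hence $\N$ is a factor, and it is amenable because $\bbZ^2$ is. A unitary implementing $\beta_x$ is a joint eigenvector, hence a multiple of some $u_k$. This gives (b).

If $\sum a_gv_g$ commutes with $\N$, then $u_ha_g=a_gu_{gh}$ for all $h$. The moduli of the Fourier coefficients of $a_g$ are therefore invariant under translation by $gh-h$. Thus $a_g=0$ for $g\neq1$.
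\end{proof}

The extension associated to $\N\subseteq\M$ is accordingly
\[\U(\N)\hookrightarrow\Nor_\M(\N)\twoheadrightarrow\Gamma .\]

Recall Popa's relation $\A\prec\N$~\cite{PopaStrong}. It means that $1_\A L^2(\M)$ contains a non-zero $\A$--$\N$-bimodule of finite right dimension. For unital $\A$, this says that $\A'\cap\ip{\M,e_\N}$ contains a non-zero projection of finite trace. We use the following special case of~\cite[Theorem~1.4]{PopaVaes}. It applies to $\Gamma$, which is virtually a non-abelian free group.

\begin{theorem}[Popa--Vaes]\label{T:PV}
Suppose a non-elementary hyperbolic group $G$ acts on an amenable tracial von Neumann algebra $\B$, preserving the trace, and that $\B\rtimes G$ is a factor. If $q\in\B\rtimes G$ is a non-zero projection and $\A$ is an amenable regular subalgebra of $q(\B\rtimes G)q$, then $\A\prec\B$.
\end{theorem}

\begin{proposition}\label{P:cartan}
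If $\M=\M_\theta(\Gamma)$ has a Cartan subalgebra, then $\N=\N_\theta$ has a diffuse abelian von Neumann subalgebra $\A_0$ such that $\alpha_g(\A_0)$ is unitarily conjugate to $\A_0$ in $\N$ for every $g\in\Gamma$.
\end{proposition}

\begin{proof}
Let $\A\subseteq\M$ be a Cartan subalgebra. Let $\B=\ip{\M,e_\N}=(J\N J)'$, with its canonical trace $\Tr$, and put $\Z=\A'\cap\B$. The automorphisms $\sigma_g=\Ad(Jv_gJ)$ of $\B$ preserve $\Tr$, and their fixed point algebra is $\M$. So they preserve $\Z$, and their fixed point algebra in $\Z$ is $\A$. For $x\in\B_+$ put $T(x)=\sum_g\sigma_g(x)$, an element of the extended positive part of $\M$. Then $\Tr=\tau\circ T$.

\smallskip
\textit{Claim 1: $\Z$ contains an abelian projection $e$ with $\Tr(e)=1/m$ for some integer $m\geq1$.}

By Theorem~\ref{T:PV}, $\Z$ contains a non-zero projection $e_0$ of finite trace. Then $T(e_0)$ is an integrable operator affiliated with $\A$. After cutting $e_0$ by a projection of $\A$, we may assume $T(e_0)\leq c$ for a constant $c$. We have $\tau(aT(x))=\Tr(ax)$ for $a\in\A_+$ and $x\in\Z_+$, and $\A$ is central in $\Z$. So $T$ takes the same value on equivalent projections of $\Z$.

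If $e_0\Z e_0$ were of type II, we could write $e_0$ as a sum of $n>c$ equivalent projections. One of them, say $e_1$, would satisfy $0\ne e_1\leq T(e_1)\leq c/n<1$, which is absurd. So there is a non-zero abelian projection $e\leq e_0$. The algebra $e\Z e$ contains $\A e$ and is therefore diffuse. We may thus shrink $e$ to obtain the required trace.

\smallskip
\textit{Claim 2: If $f\in\Z$ is an abelian projection with $\Tr(f)=\Tr(e)$, there is $V\in\B$ with $V^*V=e$, $VV^*=f$ and $V(e\Z e)V^*=f\Z f$.}

Consider the partial isometries $V\in\B$ such that
\[V^*V\leq e,\quad VV^*\leq f\quad\text{and}\quad V\Z V^*\cup V^*\Z V\subseteq\Z.\]
Since $e\Z e$ and $f\Z f$ are abelian, this family is closed under sums with orthogonal initial projections and orthogonal final projections. Choose $V$ maximal. The projections $e'=e-V^*V$ and $f'=f-VV^*$ have the same trace; suppose they are non-zero.

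The group $\Nor_\M(\A)$ normalizes $\Z$. As $u$ runs over this group, the supremum of the central supports in $\Z$ of the projections $ue'u^*$ lies in $\M'\cap\B=J(\N'\cap\M)J=\bbC$. So it equals $1$. Hence there are $u\in\Nor_\M(\A)$ and a non-zero partial isometry $x\in\Z$ with $x^*x\leq ue'u^*$ and $xx^*\leq f'$. Then $V+xu$ contradicts maximality, and the claim follows.

\smallskip
The decomposition $L^2(\M)=\bigoplus_g v_gL^2(\N)$ identifies $\B$ with $B(\ell^2\Gamma)\vt\N$. Under this identification $e_\N\B e_\N=\N$, and $\sigma_g=\Ad r_g\circ(\id\otimes\alpha_g)$, where $r_g\in\B$ is a translation operator. Choose $x_1,\dots,x_m\in\B$ with $x_i^*x_i=e$ and $\sum x_ix_i^*=e_\N$, and put
\[\A_0=\bigoplus_ix_i(e\Z e)x_i^*\subseteq\N.\]
Given $g$, take $V$ as in Claim 2 for $f=\sigma_g(e)$. Then $\sum_ir_g^*\sigma_g(x_i)Vx_i^*$ is a unitary of $\N$ which conjugates $\A_0$ onto $\alpha_g(\A_0)$.
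\end{proof}

\begin{remark}
In this proof, $((\Z\cup\M)'',\Z,\A)$ is a Cartan triple in the sense of~\cite{DFP}, and $V$ is a join of its partial normalizers. Claim 1 is a variant of an observation of Ioana~\cite{IoanaHT}.
\end{remark}

We turn to isomorphisms. For $i=1,2$, write $\N_i=\N_{\theta_i}$ and $\M_i=\M_{\theta_i}(\Gamma_i)$. Given automorphisms $\sigma_i$ of $\N_i$, call an $\N_1$--$\N_2$-bimodule $\K$ \emph{$(\sigma_1,\sigma_2)$-invariant} if there is a unitary $V$ on $\K$ with $V(a\xi b)=\sigma_1(a)V(\xi)\sigma_2(b)$. The next result is a variant of~\cite[Lemma~8.4]{IPP} which allows the finite normal subgroup $\{\pm1\}$.

\begin{proposition}\label{P:bimodule}
Suppose $\M_1\cong\M_2^{\,t}$. There is an irreducible $\N_1$--$\N_2$-bimodule $\K$, of finite left and right dimension, such that the group
\[S=\{(g_1,g_2)\in\Gamma_1\times\Gamma_2:\K\text{ is }(\alpha_{g_1},\alpha_{g_2})\text{-invariant}\}\]
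has the following properties.
\begin{enumerate}
\item The two projections $S\to\Gamma_i$ are onto and have finite kernels.
\item If both kernels are trivial, then $\K$ has right dimension $t$ and left dimension $1/t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cH$ be the $\M_1$--$\M_2$-bimodule given by the isomorphism. It has right dimension $t$ and left dimension $1/t$. By Lemma~\ref{L:basic}(a), it is irreducible as an $\N_1$--$\M_2$-bimodule and as an $\M_1$--$\N_2$-bimodule.

Theorem~\ref{T:PV}, applied to matrices over $\N_2$, gives a non-zero $\N_1$--$\N_2$-subbimodule of $\cH$ of finite right dimension. Its translates by the $v_g$ span $\cH$. By symmetry, $\cH$ is also spanned by subbimodules of finite left dimension. So there are projections $e$ and $f$, onto subbimodules of these two kinds, with $ef\neq0$. The closure of $ef\cH$ lies in $e\cH$ and is isomorphic to a subbimodule of $f\cH$. Both of its dimensions are therefore finite, and it contains an irreducible subbimodule $\K$.

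Note that $(g_1,g_2)\in S$ exactly when $v_{g_1}\K\cong\K v_{g_2}$. The irreducible bimodules $\K v_{g_2}$ span $\cH$, so each $v_{g_1}\K$ is isomorphic to one of them. Thus $S\to\Gamma_1$ is onto. If $(1,g)\in S$, then $L^2(\N_2)$ twisted by $\alpha_g$ is contained in $\overline\K\otimes_{\N_1}\K$. That bimodule has only finitely many irreducible summands, and the $\alpha_g$ are distinct modulo inner automorphisms. So the kernel is finite.

If the kernel is trivial, the $\K v_g$ are pairwise non-isomorphic, hence orthogonal. Then $\cH\cong\K\otimes_{\N_2}L^2(\M_2)$, and $\K$ has right dimension $t$. The remaining assertions follow by symmetry.
\end{proof}

\section{Frequencies at infinity}\label{S:freq}

This section shows that inner automorphisms do not affect the directions of high frequencies. Throughout, $(\cP,\tau)$ is a tracial von Neumann algebra with a \emph{grading}. By this we mean a continuous trace-preserving action $\beta$ of $\bbR^2$ which is trivial on $\bbZ^2$.

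For $k\in\bbZ^2$, let $\Pi_k$ be the projection of $L^2(\cP)$ onto the vectors of \emph{frequency} $k$, that is, those with $\beta_x\xi=e^{2\pi i\ip{x,k}}\xi$. Frequencies add under multiplication. Write $[k]$ for the point of the real projective line $\bbP^1$ determined by $k\neq0$. For $\varphi\in C(\bbP^1)$, put
\[\Pi_\varphi=\Pi_0+\sum_{k\neq0}\varphi([k])\Pi_k.\]
An automorphism $\vartheta$ has \emph{type} $g\in\SL_2(\bbZ)$ if $\vartheta=\Ad w\circ\sigma$, where $w\in\U(\cP)$ and $\sigma$ is a trace-preserving automorphism with $\sigma\Pi_k=\Pi_{gk}\sigma$ for all $k$.

\begin{lemma}\label{L:transport}
Let $\vartheta=\Ad w\circ\sigma$ have type $g$. Let $\cP_0$ be a von Neumann subalgebra containing $w$ and invariant under $\beta$ and $\sigma$. Suppose $(\xi_i)$ is a net in $L^2(\cP)$ with $\Pi_k\xi_i\to0$ for each $k$, and with
\[\norm{b\xi_i}_2\leq C\norm b_2\quad\text{and}\quad\norm{\xi_ib}_2\leq C\norm b_2\qquad(b\in\cP_0).\]
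Then for every $\varphi\in C(\bbP^1)$,
\[\ip{\Pi_\varphi\vartheta\xi_i,\vartheta\xi_i}-\ip{\Pi_{\varphi\circ g}\xi_i,\xi_i}\to0.\]
\end{lemma}

\begin{proof}
The assertion is an identity when $w=1$, and $(\sigma\xi_i)$ satisfies the same hypotheses as $(\xi_i)$. So we may assume $\sigma=\id$ and $g=1$.

Given $\eps>0$, let $a\in\cP_0$ be a Fej\'er mean of $w$ with $\norm{a-w}_2<\eps$. Then $\norm a\leq1$ and $a$ has finitely many frequencies. Put $V\xi=a\xi a^*$. The hypotheses give
\[\norm{\vartheta\xi_i-V\xi_i}_2\leq2C\eps\quad\text{and}\quad\norm{V^*V\xi_i-\xi_i}_2\leq4C\eps.\]
For fixed $l$, we have $\varphi([k+l])-\varphi([k])\to0$ as $k\to\infty$. So $\Pi_\varphi V-V\Pi_\varphi$ is a finite sum of operators $W\sum_kf(k)\Pi_k$, with $W$ bounded and $f\in c_0(\bbZ^2)$. It follows that $(\Pi_\varphi V-V\Pi_\varphi)\xi_i\to0$. Therefore
\[\ip{\Pi_\varphi V\xi_i,V\xi_i}-\ip{\Pi_\varphi\xi_i,V^*V\xi_i}\to0.\]
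Letting $\eps\to0$ completes the proof.
\end{proof}

Now fix a free ultrafilter $\omega$ on $\mathbb N$ and a \emph{scale}, that is, a sequence of numbers $\kappa_j\geq1$. On the Hilbert space ultrapower of $L^2(\cP)$, let $Q_r$ be the projection given by the sequence $\sum_{|k|\leq r\kappa_j}\Pi_k$. Put $Q=\sup_rQ_r$ and
\[\D=\{y\in\cP^\omega:Qy=y\}.\]
Automorphisms of $\cP$ act on $\cP^\omega$ coordinatewise.

\begin{lemma}\label{L:low}
The set $\D$ is a von Neumann algebra containing $\cP$, and the trace-preserving expectation $E:\cP^\omega\to\D$ is the restriction of $Q$. Every automorphism $\vartheta$ of type $g$ preserves $\D$ and commutes with $E$.

If $\kappa_j\to\infty$, then $\gamma_x=(\beta_{x/\kappa_j})_j$ defines a continuous action of $\bbR^2$ on $\D$ which fixes $\cP$, and $\vartheta\gamma_x\vartheta^{-1}=\gamma_{g^{-T}x}$. The spectral measure of $y=(y_j)\in\D$ for this action is
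\begin{equation}\label{E:spec}
\lim_\omega\sum_k\norm{\Pi_ky_j}_2^2\,\delta_{k/\kappa_j}.
\end{equation}
\end{lemma}

\begin{proof}
Choose a probability density $F$ on $\bbR^2$ whose Fourier transform is supported in the unit disc. The maps $\int\beta_{x/(r\kappa_j)}F(x)\,dx$ define a contraction $\Phi_r$ of $\cP^\omega$. As $r\to\infty$, $\Phi_r(y)\to Qy$ in $L^2$. So $Q$ maps the unit ball of $\cP^\omega$ into itself. Moreover, each element of $\D$ is a bounded $L^2$-limit of elements whose $j$th coordinate has frequencies $O(\kappa_j)$. Such elements form a $*$-algebra, which proves the first assertion.

Write $\vartheta=\Ad w\circ\sigma$. Clearly $\sigma(\D)=\D$, and $w\in\cP\subseteq\D$. So $\vartheta(\D)=\D$, and $\vartheta$ commutes with $E$. For $y\in\D$, the measures in~\eqref{E:spec} are tight along $\omega$, and the Fourier transform of their limit is $x\mapsto\ip{\gamma_xy,y}$. This gives continuity and~\eqref{E:spec}. Finally, $\sigma\beta_x\sigma^{-1}=\beta_{g^{-T}x}$, and $\gamma_x(w)=w$ when $\kappa_j\to\infty$.
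\end{proof}

For $y\in\cP^\omega$, write $y-E(y)=(y_j')$. Define a measure $\nu_y$ on $\bbP^1$ by
\[\int\varphi\,d\nu_y=\lim_\omega\ip{\Pi_\varphi y'_j,y'_j}.\]
It has total mass $\norm{y-E(y)}_2^2$, and $\nu_{y^*}=\nu_y$. An element $g\in\SL_2(\bbZ)$ of infinite order has a set $\Fix(g)$ of one or two fixed points in $\bbP^1$, and it has no other recurrent points.

\begin{lemma}\label{L:high}
Let $y,z\in\cP^\omega$.
\begin{enumerate}
\item If $y$ is fixed by an automorphism of type $g$, and $g$ has infinite order, then $\nu_y$ is supported on $\Fix(g)$.
\item If $\nu_y$ and $\nu_z$ have disjoint supports, then $E(yz)=E(y)E(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas~\ref{L:transport} and~\ref{L:low}, the measure $\nu_y$ in (a) is $g$-invariant. Now apply Poincar\'e recurrence.

For (b), we may assume $E(y)=E(z)=0$. It suffices to show $\tau(dyz)=0$ when $d=(d_j)\in\cP^\omega$ and $d_j$ has frequencies of length at most $r\kappa_j$. Choose disjoint closed neighbourhoods $O$ and $O'$ of the two supports, and let $r'>r$. Replace $y_j$ by its projection onto the frequencies $k$ with $|k|>r'\kappa_j$ and $[k]\in O$. Do the same for $z_j$, using $O'$. The errors tend to $0$ in $L^2$ along $\omega$, so $\lim_\omega\tau(d_jy_jz_j)$ is unchanged. If $r'$ is large enough, any two of the remaining frequencies $k$ of $y_j$ and $k'$ of $z_j$ satisfy $|k+k'|>r\kappa_j$. So the traces vanish.
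\end{proof}

\section{The entropy of an invariant abelian subalgebra}\label{S:entropy}

Our aim in this section is to show that the subalgebra in Proposition~\ref{P:cartan} cannot exist. Let $\N=\N_\theta$. Until Theorem~\ref{T:noCartan} we assume that:
\begin{itemize}
\item $\A\subseteq\N$ is a diffuse abelian von Neumann subalgebra; and
\item for each $g\in\Gamma$ there is $w_g\in\U(\N)$ such that $\vartheta_g=\Ad w_g\circ\alpha_g$ satisfies $\vartheta_g(\A)=\A$.
\end{itemize}
We grade $\cP=\N\vt\A$ by letting $\beta$ act on the first factor. Then $\vartheta_g\otimes\vartheta_g$ has type $g$.

For a positive semidefinite $2\times2$ real matrix $\Sigma$, let $G_\Sigma$ be the Gaussian measure on $\bbR^2$ for which $T_\Sigma=\int\beta_x\,dG_\Sigma(x)$ satisfies $T_\Sigma(u_h)=e^{-\ip{\Sigma h,h}}u_h$. Put $g\cdot\Sigma=g^{-T}\Sigma g^{-1}$, so that $\alpha_gT_\Sigma\alpha_g^{-1}=T_{g\cdot\Sigma}$. For positive definite $\Sigma$, define
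\[\rho_\Sigma=\sum_he^{-\ip{\Sigma h,h}}\,u_h\otimes E_\A(u_h^*)\in\cP.\]
The series converges in norm, and
\begin{equation}\label{E:rho}
\tau\big(\rho_\Sigma(b\otimes a)\big)=\tau\big(T_\Sigma(b)a\big)\qquad(b\in\N,\ a\in\A).
\end{equation}
Since $E_\A T_\Sigma$ is completely positive and $\A$ is abelian, the right side defines a state on the algebraic tensor product. Hence $\rho_\Sigma\geq0$, and $\xi_\Sigma:=\rho_\Sigma^{1/2}$ is a unit vector of $L^2(\cP)$. We identify a number $s>0$ with the matrix $sI$.

\begin{lemma}\label{L:xi}
The following statements hold.
\begin{enumerate}
\item $\norm{(b\otimes1)\xi_\Sigma}_2=\norm{\xi_\Sigma(b\otimes1)}_2=\norm b_2$ for $b\in\N$.
\item $\Pi_k\xi_\Sigma\to0$ as $\Sigma\to0$, for each $k$.
\item $\norm{(\vartheta_g\otimes\vartheta_g)\xi_\Sigma-\xi_{g\cdot\Sigma}}_2\to0$ as $\Sigma\to0$, for each $g\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
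Part (a) follows from~\eqref{E:rho} with $a=1$.

For (b), choose a partition of unity $p_1,\dots,p_n$ in $\A$ with $\tau(p_i)=1/n$, and put $q=\sum p_i\otimes p_i$. By~\eqref{E:rho}, $\tau(\rho_\Sigma q)\to1$, so $\norm{q\xi_\Sigma-\xi_\Sigma}_2\to0$. For $a\in\A$ we have $\norm{q(u_k\otimes a)}_2^2=\norm a_2^2/n$. Hence $\norm{\Pi_kq}\leq n^{-1/2}$, where $q$ acts by left multiplication. As $n$ is arbitrary, (b) follows.

For (c), put $c_x=w_g\beta_x(w_g)^*$. By~\eqref{E:rho}, the elements $(\vartheta_g\otimes\vartheta_g)\rho_\Sigma$ and $\rho_{g\cdot\Sigma}$ are the densities of the functionals
\[b\otimes a\mapsto\int\tau(c_x\beta_x(b)c_x^*a)\,dG_{g\cdot\Sigma}(x)\quad\text{and}\quad b\otimes a\mapsto\int\tau(\beta_x(b)a)\,dG_{g\cdot\Sigma}(x).\]
Since $\A$ is abelian, the formula $(b\otimes a)\zeta=\beta_x(b)\zeta a$ defines a representation of $\N\otimes_{\min}\A$ on $L^2(\N)$. The two integrands are its vector states at $c_x^*$ and at $1$. Therefore
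\[\norm{(\vartheta_g\otimes\vartheta_g)\rho_\Sigma-\rho_{g\cdot\Sigma}}_1\leq2\int\norm{\beta_x(w_g)-w_g}_2\,dG_{g\cdot\Sigma}(x)\longrightarrow0.\]
The Powers--St{\o}rmer inequality, $\norm{a^{1/2}-b^{1/2}}_2^2\leq\norm{a-b}_1$ for $a,b\geq0$, gives (c).
\end{proof}

Define the \emph{entropy} and the \emph{overlap} by
\[D(\Sigma)=\tau(\rho_\Sigma\log\rho_\Sigma)\quad\text{and}\quad O(\Sigma,\Sigma')=\sup_{x\in\bbR^2}\ip{\beta_x\xi_\Sigma,\xi_{\Sigma'}}.\]
The overlap is symmetric and takes values in $[0,1]$. Jensen's inequality gives
\begin{equation}\label{E:jensen}
0\leq D(\Sigma)\leq\log\norm{\rho_\Sigma}_2^2.
\end{equation}
The next lemma is the familiar comparison between relative entropy and Hellinger affinity.

\begin{lemma}\label{L:overlap}
If $\Sigma\leq\Sigma'$, then $O(\Sigma,\Sigma')\geq\exp\big(-\tfrac12(D(\Sigma)-D(\Sigma'))\big)$. In particular, $D(\Sigma)\geq D(\Sigma')$.
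\end{lemma}

\begin{proof}
Let $G=G_{\Sigma'-\Sigma}$, so that $\rho_{\Sigma'}=\int\beta_x(\rho_\Sigma)\,dG(x)$. By the spectral theorem for commuting left and right multiplications, there is a compactly supported probability measure $\mu$ on $[0,\infty)^2$ with
\[\int f_1(a)f_2(b)\,d\mu(a,b)=\int\tau\big(f_1(\beta_x(\rho_\Sigma))f_2(\rho_{\Sigma'})\big)\,dG(x).\]
Put $d\mu'=a\,d\mu$. Then $\int f(b)\,d\mu'=\tau(\rho_{\Sigma'}f(\rho_{\Sigma'}))$. So $\mu'$ is a probability measure, $a,b>0$ almost everywhere for $\mu'$, and
\[\int\log a\,d\mu'=D(\Sigma),\qquad\int\log b\,d\mu'=D(\Sigma'),\]
with both integrals absolutely convergent. By Jensen's inequality,
\[O(\Sigma,\Sigma')\geq\int\sqrt{ab}\,d\mu=\int\sqrt{b/a}\,d\mu'\geq\exp\big(\tfrac12(D(\Sigma')-D(\Sigma))\big).\qedhere\]
\end{proof}

The following estimate is the main step of the section. It does not use the irrationality of $\theta$.

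\begin{proposition}\label{P:lower}
There is a constant $C$ such that $D(s)\geq\frac34\log(1/s)-C$ for all $s>0$.
\end{proposition}

\begin{proof}
For $T\geq2$, let $F_T=\{g\in\Gamma:\norm g\leq T\}$. This set is closed under inversion. Define $\varphi_g\in C(\bbP^1)$ by $\varphi_g([v])=|v|/|g^{-1}v|$, and let $K_T$ be the supremum of $\sum_{g\in F_T}\varphi_g$. By Lemma~\ref{L:count}, we may fix $T$ so large that
\begin{equation}\label{E:T}
|F_T|\geq2K_TT^{3/4}.
\end{equation}
Below, $o(1)$ refers to the limit $s\to0$, with $T$ fixed.

Let $r$ be either $sT^{-2}$ or $sT^2$. The operators $\Pi_{\varphi_g}$ and $\Pi_{1/\varphi_g}$ are positive, are inverse to each other, and commute with $\beta$. So the Cauchy--Schwarz inequality gives
\[O(r,g\cdot s)^2\leq\ip{\Pi_{\varphi_g}\xi_r,\xi_r}\ip{\Pi_{1/\varphi_g}\xi_{g\cdot s},\xi_{g\cdot s}}.\]
Note that $(1/\varphi_g)\circ g=\varphi_{g^{-1}}$. Lemma~\ref{L:xi}, together with Lemma~\ref{L:transport} for $\cP_0=\N\otimes1$, shows that the last factor equals $\ip{\Pi_{\varphi_{g^{-1}}}\xi_s,\xi_s}+o(1)$. We sum over $F_T$ and apply Cauchy--Schwarz once more. The zero frequency contributes $o(1)$ by Lemma~\ref{L:xi}(b), so
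\begin{equation}\label{E:sum}
\sum_{g\in F_T}O(r,g\cdot s)\leq K_T+o(1).
\end{equation}

Put $\Delta(s)=D(sT^{-2})-D(sT^2)$. For $g\in F_T$ we have $sT^{-2}\leq g\cdot s\leq sT^2$. Apply Lemma~\ref{L:overlap} to both of these inequalities and multiply. The terms $D(g\cdot s)$ cancel, leaving
\[O(sT^{-2},g\cdot s)\,O(sT^2,g\cdot s)\geq e^{-\Delta(s)/2}.\]
So the average of these two overlaps is at least $e^{-\Delta(s)/4}$. By~\eqref{E:sum}, $|F_T|e^{-\Delta(s)/4}\leq2K_T$ for all small $s$. Then~\eqref{E:T} gives
\[D(sT^{-2})-D(sT^2)\geq3\log T=\tfrac34\log T^4\]
for all small $s$. Sum this along a geometric progression of ratio $T^{-4}$. Since $D(s)$ is non-negative and non-increasing, the result follows.
\end{proof}

\begin{theorem}\label{T:noCartan}
Let $\theta$ be irrational and let $\Gamma$ have finite index in $\SL_2(\bbZ)$. Then no diffuse abelian von Neumann subalgebra of $\N_\theta$ has a $\Gamma$-invariant unitary conjugacy class. Consequently, $\M_\theta(\Gamma)$ has no Cartan subalgebra.
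\end{theorem}

\begin{proof}
Suppose $\A$ is such a subalgebra. Since $\A$ is abelian, the formula $b\otimes b'\mapsto\tau(E_\A(b)E_\A(b'))$ defines a state of $\N\otimes_{\min}\N$. Its value at $\sum_he^{-2s|h|^2}u_h\otimes u_h^*$ is $\norm{\rho_s}_2^2$.

As $\theta$ is irrational, there are arbitrarily large $q$ with $|\theta-a/q|\leq q^{-2}$ for some $a$ prime to $q$. Take $s=1/(2q^2)$. Lemma~\ref{L:swap} and~\eqref{E:jensen} give
\[D(s)\leq\log(Cq)=\tfrac12\log(1/s)+C',\]
with constants independent of $q$. This contradicts Proposition~\ref{P:lower}. The last assertion follows from Proposition~\ref{P:cartan}.
\end{proof}

\section{The linear map associated to a bimodule}\label{S:bimodule}

Throughout this section, $\M_1\cong\M_2^{\,t}$, and $\K$ and $S$ are as in Proposition~\ref{P:bimodule}. We will attach a real $2\times2$ matrix to $\K$ and use it, in Theorem~\ref{T:rigid}, to compare $\theta_1$ with $\theta_2$.

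Write $\K=p(\bbC^n\otimes L^2(\N_2))$, where $p$ is a projection in $\cL=M_n(\bbC)\otimes\N_2$. The left action is a normal unital embedding $\psi:\N_1\to p\cL p$ with trivial relative commutant. Let $\alpha$ and $\beta$ act on the second factor of $\cL$; in particular, $\cL$ is graded. Then $\K$ is $(\sigma_1,\sigma_2)$-invariant exactly when
\begin{equation}\label{E:inv}
\psi\circ\sigma_1=\Ad w\circ\sigma_2\circ\psi\quad\text{for some }w\in\U(\cL).
\end{equation}
Put $y_h=\psi(u_h)$. The formula $m_h(k)=\norm{\Pi_ky_h}_2^2/\norm p_2^2$ defines a probability measure $m_h$ on $\bbZ^2$.

\begin{definition}
A bounded family $(z_i)$ in $\cL$ is \emph{concentrated at} a family $(k_i)$ in $\bbR^2$ if
\[\lim_{r\to\infty}\,\sup_i\sum_{|k-k_i|>r}\norm{\Pi_kz_i}_2^2=0.\]
\end{definition}

If $(z_i)$ and $(z_i')$ are concentrated at $(k_i)$ and $(k_i')$, then $(z_iz_i')$ is concentrated at $(k_i+k_i')$. To see this, truncate $z_i$ to the frequencies within $r$ of $k_i$. The truncations are bounded in norm for fixed $r$. Then truncate $z_i'$ at a much larger radius. Also, if a family bounded away from $0$ in $L^2$ is concentrated at both $(k_i)$ and $(k_i')$, then $k_i-k_i'$ is bounded.

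The next proposition is the key step. Let $h_1,h_2$ be the standard basis of $\bbZ^2$, and put $h_3=h_1+h_2$.

\begin{proposition}\label{P:tight}
For $i=1,2$, the family $(y_{Rh_i})_{R\in\bbZ}$ is concentrated at some family of points.
\end{proposition}

\begin{proof}
By symmetry we take $i=1$. Let $\overline\cL$ be the conjugate algebra, and put $\cP=\cL\vt\overline\cL$ and $Y_h=y_h\otimes\overline{y_h}$. Then $Y_hY_k=Y_{h+k}$ and $Y_h^*=Y_{-h}$. Unless stated otherwise, $\cP$ is graded by $\beta_x\otimes\overline{\beta_x}$. The normalized frequency distribution $n_h$ of $Y_h$ is then the law of $k-k'$, where $k$ and $k'$ are independent with law $m_h$.

It suffices to show that the measures $n_{Rh_1}$ are tight. Indeed, in that case there is $r_0$ such that each $m_{Rh_1}$ gives mass at least $1/2$ to some disc of radius $r_0$. If $k_R$ is the center of this disc, then
\[m_{Rh_1}(|k-k_R|>r+r_0)\leq2\,n_{Rh_1}(|k|>r).\]

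Suppose tightness fails. Then there are $\eps\in(0,1/2)$ and integers $R_j$ with $n_{R_jh_1}(|k|\geq j)\geq\eps$. Let $\kappa_j\geq j$ be the largest number such that $n_{R_jh_1}(|k|\geq\kappa_j)\geq\eps$. Thus
\begin{equation}\label{E:scale}
n_{R_jh_1}(|k|\geq\kappa_j)\geq\eps\quad\text{and}\quad n_{R_jh_1}(|k|\leq\kappa_j)>1/2.
\end{equation}
Let $\D$, $E$ and $\gamma$ be as in Lemma~\ref{L:low} for this scale. For $i=1,2,3$, put
\[Z_i=(Y_{R_jh_i})_j\in\cP^\omega\quad\text{and}\quad z_i=E(Z_i).\]
The $Z_i$ are commuting unitaries of $Y_0\cP^\omega Y_0$, and $Z_3=Z_1Z_2$. By~\eqref{E:scale}, $z_1\neq0$.

Choose a non-trivial unipotent $a_i\in\Gamma_1$ fixing $h_i$, and choose $b_i\in\Gamma_2$ with $(a_i,b_i)\in S$. For $i\neq l$, the group generated by $a_i$ and $a_l$ is non-amenable. By Proposition~\ref{P:bimodule}(a), each $b_i$ has infinite order, and the group generated by $b_i$ and $b_l$ is non-amenable. Stabilizers of points of $\bbP^1$ are solvable, so the sets $\Fix(b_i)$ are pairwise disjoint. After squaring $a_i$ and $b_i$, we may assume that $b_i$ has positive eigenvalues. Choose an eigenline $\ell_i$ of $b_i$. The three lines $\ell_i$ are distinct, and $\ker(b_i-1)\subseteq\ell_i$.

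By~\eqref{E:inv}, there are $w_i\in\U(\cL)$ such that
\[\vartheta_i=\Ad(w_i\otimes\overline{w_i})\circ(\alpha_{b_i}\otimes\overline{\alpha_{b_i}})\]
maps $Y_h$ to $Y_{a_ih}$. This automorphism has type $b_i$, and it fixes $Z_i$ and $z_i$.

\smallskip
\textit{Claim 1: $z_3=z_1z_2$, $z_1=z_3z_2^*$ and $z_2=z_1^*z_3$.}

These relations hold for the $Z_i$. By Lemma~\ref{L:high}(a), the measures $\nu_{Z_i}$ have disjoint supports. Now apply Lemma~\ref{L:high}(b).

\smallskip
\textit{Claim 2: $\gamma_x(z_i)=z_i$ when $x\perp\ell_i$, and $\vartheta_i(\gamma_x(z_i))=\gamma_x(z_i)$ for all $x$.}

By Lemma~\ref{L:low}, the spectral measure of $z_i$ is a finite $b_i$-invariant measure on $\bbR^2$. By Poincar\'e recurrence, it is supported on $\ker(b_i-1)$. This gives the first statement. It also shows that $\gamma_{b_i^{-T}x}(z_i)=\gamma_x(z_i)$, which gives the second.

\smallskip
\textit{Claim 3: If $x\perp\ell_3$, then $c(x):=z_1^*\gamma_x(z_1)$ is a scalar multiple of $Y_0$.}

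By Claims 1 and 2, $\gamma_x(z_1)=z_3\gamma_x(z_2)^*$. Hence
\[c(x)=z_1^*z_3\gamma_x(z_2)^*=z_2\gamma_x(z_2)^*.\]
By Claim 2 and the two formulas for $c(x)$, this element is fixed by both $\vartheta_1$ and $\vartheta_2$.

Now use the constant scale $1$, and either of the gradings $\beta\otimes\id$ and $\id\otimes\overline\beta$. The automorphism $\vartheta_i$ has type $b_i$ for these gradings as well. Since $\Fix(b_1)\cap\Fix(b_2)=\emptyset$, Lemma~\ref{L:high}(a) gives $\nu_{c(x)}=0$ in both cases. So the frequencies of $c(x)$ are tight in each tensor factor. The joint frequency spaces are finite dimensional, and therefore $c(x)\in\cP$.

Conjugation by $y_h\otimes\overline p$ or by $p\otimes\overline{y_h}$ multiplies $Z_1$ by a scalar of modulus one. These conjugations commute with $E$ and $\gamma_x$, because they are given by elements of $\cP$. So they fix $c(x)$. As $\psi(\N_1)$ has trivial relative commutant in $p\cL p$, the claim follows.

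\smallskip
By Claim 1, $z_1=z_1z_2z_2^*=z_1c(0)$. Since $z_1\neq0$, Claim 3 gives $z_1^*z_1=c(0)=Y_0$. Hence $\norm{z_1}_2=\norm{Z_1}_2$, and $Z_1=z_1\in\D$. By Claim 3 again, $Z_1$ is an eigenvector of $\gamma_x$ for $x\perp\ell_3$. It is fixed by $\gamma_x$ for $x\perp\ell_1$. Thus its spectral measure is a point mass. By~\eqref{E:spec}, this measure is symmetric about the origin, so it is supported at $0$. But~\eqref{E:spec} and~\eqref{E:scale} show that it gives positive mass to the closed set $\{|k|\geq1\}$. This is a contradiction.
\end{proof}

\begin{proposition}\label{P:linear}
There is $L\in\GL_2(\bbR)$ with the following properties.
\begin{enumerate}
\item The family $(y_h)_{h\in\bbZ^2}$ is concentrated at $(Lh)$.
\item $Lg_1=g_2L$ for all $(g_1,g_2)\in S$.
\item $\K$ is $(\beta_{L^Tx},\beta_x)$-invariant for all $x\in\bbR^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Up to a scalar of modulus one, $y_{h+h'}$ equals $y_hy_{h'}$. Proposition~\ref{P:tight} therefore shows that $(y_h)$ is concentrated at some family $(k(h))$, and that $k(h+h')-k(h)-k(h')$ is bounded. Then $Lh=\lim_n2^{-n}k(2^nh)$ is additive, and $k(h)-Lh$ is bounded. This proves (a).

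If $(g_1,g_2)\in S$, then $y_{g_1h}=w\alpha_{g_2}(y_h)w^*$ for a fixed unitary $w$. So $(y_{g_1h})$ is concentrated at both $(Lg_1h)$ and $(g_2Lh)$, which gives (b). If $L=0$, then (a) makes $\{y_h\}$ precompact in $L^2(\cL)$. This is impossible, as the $y_h$ are orthogonal and have equal norms. By (b), $\ker L$ is $\Gamma_1$-invariant, so $L$ is invertible.

For (c), put $\psi_1=\beta_x\circ\psi$ and $\psi_2=\psi\circ\beta_{L^Tx}$. By (a), for all small $x$,
\[\sup_h\norm{\psi_1(u_h)-\psi_2(u_h)}_2=\sup_h\norm{\beta_x(y_h)-e^{2\pi i\ip{x,Lh}}y_h}_2\leq\tfrac12\norm p_2.\]
Let $a$ be the element of least $L^2$-norm in the closed convex hull of $\{\psi_1(u_h)\psi_2(u_h)^*\}$. Then $\norm{a-p}_2\leq\frac12\norm p_2$, so $a\neq0$. By uniqueness, $\psi_1(u_h)a=a\psi_2(u_h)$ for all $h$. By irreducibility, $a$ is a multiple of a partial isometry from $p$ to $\beta_x(p)$. So (c) holds for small $x$. The set of $x$ for which it holds is a subgroup, hence is all of $\bbR^2$.
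\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}\label{T:rigid}
Let $\theta_1,\theta_2$ be irrational, and let $\Gamma_1,\Gamma_2$ have finite index in $\SL_2(\bbZ)$. If $\M_{\theta_1}(\Gamma_1)\cong\M_{\theta_2}(\Gamma_2)^t$, then $\Lambda_{\theta_2}=t\Lambda_{\theta_1}$, and $\Gamma_1$ and $\Gamma_2$ are conjugate in $\GL_2(\bbZ)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:linear}(b), $S$ is the graph of an isomorphism $g\mapsto LgL^{-1}$ from $\Gamma_1$ onto $\Gamma_2$. By Proposition~\ref{P:bimodule}(b), $\K$ has right dimension $t$ and left dimension $1/t$. That is, $\psi$ maps onto $p\cL p$, and $p$ has trace $t$ for $\Tr_n\otimes\tau$, where $\Tr_n$ is the unnormalized matrix trace.

Proposition~\ref{P:linear}(c) now shows that $\beta_x$ is inner on $\N_2$ exactly when $\beta_{L^Tx}$ is inner on $\N_1$. By Lemma~\ref{L:basic}(b),
\begin{equation}\label{E:lattice}
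L^T(\Lambda_{\theta_2}\times\Lambda_{\theta_2})=\Lambda_{\theta_1}\times\Lambda_{\theta_1}.
\end{equation}
Each $\Gamma_i$ spans $M_2(\bbQ)$, so conjugation by $L$ is an automorphism of $M_2(\bbQ)$. By the Skolem--Noether theorem, $L$ is a real multiple of an integer matrix. Using Smith normal form, write $L=g\operatorname{diag}(\lambda,\lambda')g'$, with $g,g'\in\GL_2(\bbZ)$, $\lambda,\lambda'>0$ and $\lambda/\lambda'\in\bbQ$. Then~\eqref{E:lattice} gives
\[\lambda\Lambda_{\theta_2}=\Lambda_{\theta_1}=\lambda'\Lambda_{\theta_2}.\]
Since $\Lambda_{\theta_2}$ is free abelian of finite rank, $\lambda=\lambda'$. Thus $L\in\lambda\GL_2(\bbZ)$, and the groups are conjugate. It remains to show that $\lambda=1/t$.

Use the trace $\Tr_n\otimes\tau$ on $\cL$, and put $d=(\Tr_n\otimes\id)(p)\in\N_2$. The vectors $t^{-1/2}y_h$ form an orthonormal basis of $pL^2(\cL)p$. So, with $(e_{ij})$ the matrix units,
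\[\sum_hm_h(k)=\sum_{i,j}\norm{p(e_{ij}\otimes u_k)p}_2^2=\tau(u_k^*du_kd).\]
Given $\eps>0$, Proposition~\ref{P:linear}(a) provides $r$ such that, for all $R$,
\[(1-\eps)\,\#\{h:|Lh|\leq R\}\leq\sum_{|k|\leq R+r}\tau(u_k^*du_kd).\]
Divide by $\pi R^2$ and let $R\to\infty$. The left side tends to $(1-\eps)\lambda^{-2}$. By the mean ergodic theorem, the right side tends to $\tau(d)^2=t^2$. Hence $\lambda\geq1/t$.

The same argument applies to $\overline\K$, with the two factors interchanged and $t$ replaced by $1/t$. Let $\widetilde L$ be the resulting matrix. Proposition~\ref{P:linear}(c), for $\K$ and for $\overline\K$, shows that $\beta_{x-\widetilde L^TL^Tx}$ is inner on $\N_2$ for every $x$. Only countably many $\beta_y$ are inner, so $\widetilde L=L^{-1}$. Therefore $1/\lambda\geq t$, and the proof is complete.
\end{proof}

\section{Examples}\label{S:examples}

We now show that, for the full group $\SL_2(\bbZ)$, the condition in Theorem~\ref{T:rigid} is also sufficient. The isomorphisms are equivariant versions of well-known ones for rotation algebras.

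\subsection{Isomorphisms between rotation factors}

\begin{lemma}\label{L:moves}
We have $\M_\theta\cong\M_{\theta+1}\cong\M_{-\theta}$. If $\theta>0$, then $\M_{1/\theta}\cong\M_\theta^{\,\theta}$.
\end{lemma}

\begin{proof}
Put $\chi(h)=1$ for $h\in2\bbZ^2$ and $\chi(h)=-1$ otherwise. This function is $\SL_2(\bbZ)$-invariant, and $\chi(h)\chi(k)\chi(h+k)=(-1)^{\det(h,k)}$. So $u_h\mapsto\chi(h)u_h$ induces $\M_\theta\cong\M_{\theta+1}$. If $g_0\in\GL_2(\bbZ)$ has determinant $-1$, then $u_h\mapsto u_{g_0h}$ and $v_g\mapsto v_{g_0gg_0^{-1}}$ induce $\M_\theta\cong\M_{-\theta}$. Note also that $\M_\theta^{\mathrm{op}}\cong\M_{-\theta}$.

Let $W(v)$, $v\in\bbR^2$, be the Weyl operators on $L^2(\bbR)$, normalized so that $W(v)W(v')=e^{\pi i\det(v,v')}W(v+v')$. By Rieffel's theorem on pairs of lattices~\cite{RieffelLat}, the map $u_h\mapsto W(\theta^{1/2}h)$ makes $L^2(\bbR)$ an $\N_\theta$-module of dimension $\theta$. Its commutant is the copy of $\N_{1/\theta}$ generated by the $W(\theta^{-1/2}h)$.

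The metaplectic representation~\cite{Folland} gives a projective representation $\pi$ of $\SL_2(\bbZ)$ with $\pi(g)W(v)\pi(g)^*=W(gv)$. Since $\SL_2(\bbZ)=\bbZ_4*_{\bbZ_2}\bbZ_6$, we have $H^2(\SL_2(\bbZ),\mathbb T)=0$. So we may take $\pi$ to be a unitary representation. Then $L^2(\bbR)\otimes\ell^2(\SL_2(\bbZ))$ is an $\M_\theta$-module of dimension $\theta$. By the commutation theorem for crossed products~\cite[Chapter~X]{Takesaki}, its commutant is $\M_{1/\theta}$. Hence $\M_{1/\theta}\cong(\M_\theta^{\mathrm{op}})^\theta\cong\M_\theta^{\,\theta}$.
\end{proof}

\begin{theorem}\label{T:class}
Let $\theta,\theta'$ be irrational and let $t>0$. Then $\M_{\theta'}\cong\M_\theta^{\,t}$ if and only if $\Lambda_\theta=t\Lambda_{\theta'}$. In particular, $\M_\theta\cong\M_{\theta'}$ if and only if $\theta'\in\pm\theta+\bbZ$. Also, $\M_\theta$ and $\M_{\theta'}$ are stably isomorphic if and only if $\theta$ and $\theta'$ lie in the same orbit of $\GL_2(\bbZ)$ acting by M\"obius transformations.
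\end{theorem}

\begin{proof}
Necessity is Theorem~\ref{T:rigid}. The equality $\Lambda_\theta=t\Lambda_{\theta'}$ says that $t=c\theta+d$ and $t\theta'=a\theta+b$ for some $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\bbZ)$. So we must show that
\[\M_{(a\theta+b)/(c\theta+d)}\cong\M_\theta^{\,|c\theta+d|}.\]
The matrices for which this holds for all irrational $\theta$ form a group, because $|c\theta+d|$ is a cocycle. By Lemma~\ref{L:moves}, this group contains the generators of $\GL_2(\bbZ)$ which act by $\theta\mapsto\theta+1$, $\theta\mapsto-\theta$ and $\theta\mapsto1/\theta$. The remaining assertions are special cases.
\end{proof}

\subsection{Fundamental groups}

\begin{corollary}
For irrational $\theta$, the fundamental group of $\M_\theta$ is $\{t>0:t\Lambda_\theta=\Lambda_\theta\}$. It is trivial unless $\theta$ is quadratic, in which case it is infinite cyclic.
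\end{corollary}

\begin{proof}
The first statement is Theorem~\ref{T:class} with $\theta'=\theta$. The ring $\{t\in\bbR:t\Lambda_\theta\subseteq\Lambda_\theta\}$ equals $\bbZ$ unless $\theta$ is quadratic. In that case it is an order in a real quadratic field, and Dirichlet's unit theorem applies.
\end{proof}

\begin{example}
The fundamental group of $\M_{\sqrt2}$ is generated by $1+\sqrt2$. That of $\M_{\sqrt[3]{2}}$ is trivial. Neither factor has a Cartan subalgebra.
\end{example}

\subsection{Rational angles}

\begin{example}\label{E:rational}
Let $\theta=a/q$ in lowest terms. Then $\N_\theta$ is of type I$_q$, and its center $\D$ is generated by the $u_h$ with $h\in q\bbZ^2$. The argument of Lemma~\ref{L:basic} shows that $\D'\cap\M_\theta(\Gamma)=\N_\theta$. So $(\M_\theta(\Gamma),\N_\theta,\D)$ is a full Cartan triple. The maximal abelian subalgebras of $\N_\theta$ are regular and mutually unitarily conjugate, so each is a Cartan subalgebra of $\M_\theta(\Gamma)$. This case is known; see~\cite{NPS}. Together with Theorem~\ref{T:noCartan}, it shows that $\M_\theta(\Gamma)$ has a Cartan subalgebra if and only if $\theta$ is rational.
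\end{example}

\appendix
\section{Two elementary estimates}

Here we prove the two lemmas used in Section~\ref{S:entropy}. The first is a standard bound related to the Harish-Chandra function of $\SL_2(\bbR)$.

\begin{lemma}\label{L:count}
Let $F_T=\{g\in\Gamma:\norm g\leq T\}$. There are constants $c,C>0$ such that, for all large $T$ and all unit vectors $v\in\bbR^2$,
\[|F_T|\geq cT^2\quad\text{and}\quad\sum_{g\in F_T}|gv|^{-1}\leq CT\log T.\]
\end{lemma}

\begin{proof}
Each primitive vector $h\in\bbZ^2$ is the first column of a matrix in $\SL_2(\bbZ)$ of norm at most $2|h|$. Primitive vectors have positive density, so the first bound holds for $\SL_2(\bbZ)$. It follows for $\Gamma$ by decomposing into cosets.

For the second bound, choose a compact neighbourhood $O$ of the identity in $\SL_2(\bbR)$ whose elements have norm at most $2$, and whose translates $Og$, $g\in\Gamma$, are disjoint. Since $|gv|^{-1}\leq2|ogv|^{-1}$ for $o\in O$, the sum is at most a constant times $\int_{\norm g\leq2T}|gv|^{-1}\,dg$. Write $g=k_1\operatorname{diag}(r,r^{-1})k_2$, with $k_1,k_2$ rotations and $r\geq1$. Haar measure is a multiple of $(r^2-r^{-2})r^{-1}\,dk_1\,dr\,dk_2$, and
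\[\int_0^{2\pi}(r^2\cos^2\phi+r^{-2}\sin^2\phi)^{-1/2}\,d\phi\leq C'\,\frac{1+\log r}{r}.\]
So the integral is at most a constant times $\int_1^{2T}(1+\log r)\,dr$.
\end{proof}

\begin{lemma}\label{L:swap}
There is an absolute constant $C$ with the following property. If $a$ and $q\geq1$ are coprime integers with $|\theta-a/q|\leq q^{-2}$, then in $\N_\theta\otimes_{\min}\N_\theta$,
\[\Big\|\sum_{h\in\bbZ^2}e^{-|h|^2/q^2}u_h\otimes u_h^*\Big\|\leq Cq.\]
\end{lemma}

\begin{proof}
Put $W=u_{(1,0)}\otimes u_{(1,0)}^*$ and $Z=u_{(0,1)}\otimes u_{(0,1)}^*$. Then
\[u_{(m,n)}\otimes u_{(m,n)}^*=e^{-2\pi i\theta mn}W^mZ^n\quad\text{and}\quad WZW^*=e^{4\pi i\theta}Z.\]
Let $f(z)=\sum_ne^{-n^2/q^2}z^n$ for $|z|=1$. By Poisson summation,
\begin{equation}\label{E:poisson}
f(e^{2\pi ix})=q\sqrt\pi\sum_{l\in\bbZ}e^{-\pi^2q^2(x+l)^2}\geq0.
\end{equation}
The operator to be estimated is $\sum_mW^ma_m$, where $a_m=e^{-m^2/q^2}f(e^{-2\pi i\theta m}Z)\geq0$. Factoring it as a row times a column gives
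\[\Big\|\sum_mW^ma_m\Big\|\leq\Big\|\sum_mW^ma_mW^{-m}\Big\|^{1/2}\Big\|\sum_ma_m\Big\|^{1/2}\leq\sup_{|z|=1}\sum_me^{-m^2/q^2}f(e^{2\pi i\theta m}z).\]
As $m$ runs over $q$ consecutive integers, the points $m\theta\in\bbR/\bbZ$ lie within $1/q$ of distinct points of a translate of $q^{-1}\bbZ/\bbZ$. By~\eqref{E:poisson}, the sum of $f(e^{2\pi i\theta m}z)$ over such a block is at most $C_0q$, with $C_0$ absolute. The maxima of $e^{-m^2/q^2}$ on the blocks $[lq,(l+1)q)$, $l\in\bbZ$, have sum bounded independently of $q$. The result follows.
\end{proof}

\end{document}
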